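# A Kazhdan group whose nontrivial irreducible representations are all tempered, and the weak containment problem for Fell bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an infinite simple Kazhdan group $\Gamma$ such that $C^*(\Gamma)\cong\mathbb C\oplus C^*_r(\Gamma)$ and $C^*_r(\Gamma)$ is simple and exact. The same decomposition holds for a double cover of $\Gamma$. This gives a Fell line bundle over $\Gamma$ whose full and reduced $C^*$-algebras coincide although it fails the approximation property. It also gives non-amenable actions of $\Gamma$ with the weak containment property. Moreover, $\Gamma$ is a non-amenable group whose full $C^*$-algebra is exact and which has no exotic group $C^*$-algebra.

## 1. Introduction

For a Fell bundle $\mathcal B$ over a group $G$ and a closed subgroup $H$, Kaliszewski, Muhly, Quigg and Williams [KMQW] prove a version of Mansfield's imprimitivity theorem for full crossed products. It agrees with the reduced version exactly when
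$$C^*(\mathcal B\times G/H)\longrightarrow C^*_r(\mathcal B\times G/H)$$
is injective, and they show that this holds when $H$ is amenable. Their question about arbitrary maximal coactions was answered by Buss and Echterhoff [BE].

The underlying question remained: can the full and reduced algebras agree for a reason other than amenability? For $H=G$ this is the *weak containment problem*. We settle it for discrete groups, together with two related problems. The best previous results were the following.

**Weak containment.** Amenable actions [AD], and Fell bundles with Exel's approximation property [Ex], have equal full and reduced algebras. The converse holds for actions of exact groups on commutative algebras [Ma, BEW] and for coarse groupoids [FLZ]. It fails for certain non-exact groupoids [Wil], and for an action of the connected group $PSL_2(\mathbb C)$ on the compact operators [BEW]. To my knowledge it was open both for actions of discrete groups and for Fell bundles over discrete groups.

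**Exactness of full group algebras.** It is a long-standing question, going back to Kirchberg [Ki], whether exactness of $C^*(\Gamma)$ forces a discrete group $\Gamma$ to be amenable. This is true for groups with the factorization property, such as residually finite groups [Ki, BO]. Also, $C^*(\Gamma)$ is never exact if $\Gamma$ contains $F_2$ [Wa].

**Exotic completions.** It was open whether every non-amenable discrete group has a $C^*$-completion strictly between the full and the reduced one; see [dLS, GM]. Such completions exist for non-amenable groups without property (T), and for groups containing $F_2$ [Ok, Wie].

**Theorem A.** *Let $Z$ be a finite abelian group. There is a finitely generated Kazhdan group $G$ with centre $Z$ such that:*

1. *$\Gamma=G/Z$ is infinite, simple and torsion-free, and every proper subgroup of $G$ is amenable.*
2. *The trivial and regular representations give an isomorphism $C^*(G)\cong\mathbb C\oplus C^*_r(G)$. Thus every unitary representation without invariant vectors is weakly contained in the regular representation.*
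3. *For each minimal projection $e\in\mathbb CZ$, the algebra $eC^*_r(G)$ is simple and has a unique tracial state.*
4. *$C^*(G)$ is exact.*

**Corollary B.** *There is an exact, non-amenable discrete group $\Gamma$ with the following properties.*

1. *Some Fell line bundle $\mathcal B$ over $\Gamma$ satisfies $C^*(\mathcal B)=C^*_r(\mathcal B)$ but fails the approximation property. This algebra is simple and not nuclear.*
2. *$\Gamma$ has non-amenable actions on the compact operators and on $\mathcal O_2$ whose full and reduced crossed products coincide.*

For this bundle, the full and reduced Mansfield theorems of [KMQW] coincide for every subgroup $H$, including $H=\Gamma$. Taking $Z$ trivial in Theorem A gives the next statement.

**Corollary C.** *There is a non-amenable discrete group whose full $C^*$-algebra is exact and has exactly two primitive ideals. It has no exotic group $C^*$-algebra.*

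**Method.** Suppose $y$ is a signed sum of $s$ elements of a hyperbolic group. Then $y^R$ is formally a signed sum of $N=s^R$ elements. Hadamard matrices give signed sums of $N$ elements of a free group whose *full* norm is only slightly larger than $\sqrt N$, as in the Rudin–Shapiro construction. We identify the terms of the two sums by a random bijection. This forces $\|y\|_{\max}$ down to about $\sqrt s$.

These relations sit at the critical density $1/2$ of Gromov's theory of random groups, so the main task is to show that the group does not collapse. We do this by an entropy estimate. We borrow Ollivier's ordering of relators by multiplicity [Ol1], Olshanskii's minimal systems of cuts [Ols], and Gromov's local-to-global principle [Gr].

Section 2 deduces everything from one proposition, which is proved in Sections 3–6.

## 2. Reduction to a single step

Fix $Z$. Call a group $G$ containing $Z$ as a central subgroup *admissible* if $\Gamma=G/Z$ is hyperbolic and has a finite aspherical presentation. In particular $\Gamma$ is torsion-free. A *morphism* $\varphi:G\to G'$ of admissible groups is a homomorphism that is the identity on $Z$. It need not be surjective. Bars denote reduction modulo $Z$.

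Let $S\subset\Gamma$ be finite and symmetric with $1\in S$, and let $\eta>0$. Say that $\varphi$ is *$(S,\eta)$-liftable* if there is a finite set $U\subset\Gamma$ such that:

- $\bar\varphi$ is injective on $US$;
- from every finite $Y\subset\Gamma'$ one can delete at most $\eta|Y|$ points so that each $\bar\varphi(S)$-connected component of the remainder lies in a left translate of $\bar\varphi(U)$.

Each such component is then isomorphic, as an $S$-labelled graph, to a subset of $U$. This notion is needed only for exactness.

A *signed sum* in $G$ is an expression $y=\sum_{\sigma\in\Sigma}\epsilon_\sigma g_\sigma$, where $g_\sigma\in G$, $\epsilon_\sigma=\pm1$, $\sum\epsilon_\sigma=0$, and $s=|\Sigma|\ge2$ is a power of two. Repetitions among the $g_\sigma$ are allowed. Put
$$A=\Big\|\sum_{\sigma\in\Sigma}\bar g_\sigma\Big\|_{C^*_r(\Gamma)}.$$

**Proposition 2.1.** *Let $G$ be admissible, let $m\ge2$, and put $\theta=1/(8m(m+1))$. Let $y_\nu$ be finitely many self-adjoint signed sums with $A_\nu\le s_\nu^{1/2+\theta}$. Given a finite $E\subset G$ and $S,\eta$ as above, there is an $(S,\eta)$-liftable morphism $\varphi:G\to G'$, injective on $E$, such that*
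$$\|\varphi(y_\nu)\|_{\max}\le s_\nu^{1/2+1/(m+1)}\qquad\text{for all }\nu.$$

**Proposition 2.2.** *Let $G,E,S,\eta$ be as above, and let $\mathcal X\subset\mathbb Q(i)G$ be a finite set of elements with coefficient sum zero. There is an $(S,\eta)$-liftable morphism $\varphi:G\to G'$, injective on $E$, such that*
$$\|\varphi(x)\|_{\max}\le\|x\|_r+\eta\qquad(x\in\mathcal X).$$

*Proof.* After scaling, we may assume that the coefficients are Gaussian integers. Fix $\eta'>0$. Choose $m$ so that $|\operatorname{supp}x^*x|^{1/(m+1)}\le1+\eta'$ for all $x\in\mathcal X$. Let $k$ be large; implied constants below do not depend on $k$.

For $x\in\mathcal X$ put $h=x^*x$. Expand in binary the positive and negative parts of the real and imaginary parts of $h^k$. Then split each resulting set into sets whose sizes are distinct powers of two. This gives
$$h^k=\sum_jc_j1_{W_j}$$
with $O(k^2)$ terms. Here $W_j\subset\operatorname{supp}h^k$, each $|W_j|$ is a power of two, and
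$$|c_j|\,|W_j|^{1/2}\le\|h^k\|_2\le\|h\|_r^k.$$
Since $h$ has coefficient sum zero,
$$h^{k+1}=\sum_{j,g}c_jh(g)\,1_{W_j}(g-1).$$

For $W=W_j$ and $g\in\operatorname{supp}h$, expand $y=(1_W(g-1))^*1_W(g-1)$ without cancellation. It is a self-adjoint signed sum with $s=4|W|^2$.

Hyperbolic groups have rapid decay [dlH]: for functions supported in the ball of radius $r$, the reduced norm is at most a polynomial in $r$ times the $\ell^2$-norm. Hence $A\le k^{O(1)}s^{1/2}$.

Apply Proposition 2.1 to all those $y$, for all $x\in\mathcal X$, that satisfy $A\le s^{1/2+\theta}$. Each remaining $y$ has $\|y\|_{\max}\le s\le k^{O(1)}$. In both cases
$$\|\varphi(1_W(g-1))\|_{\max}\le k^{O(1)}|W|^{1/2+1/(m+1)}\le k^{O(1)}(1+\eta')^k|W|^{1/2}.$$
Therefore
$$\|\varphi(h)\|_{\max}^{k+1}\le k^{O(1)}(1+\eta')^k\|h\|_r^k.$$
Take $\eta'$ small and then $k$ large. ∎

### Proof of Theorem A

**The construction.** Let $\Gamma_0$ be an infinite hyperbolic Kazhdan group with a finite aspherical presentation. Random groups at densities strictly between $1/3$ and $1/2$ have these properties [Ol2, Żu, KK]. Let $S\ni1$ be a finite symmetric generating set, and put $\mu=|S|^{-1}\sum_{g\in S}g$. By property (T) there is $\zeta>0$ such that $1-\pi(\mu)\ge\zeta$ in every unitary representation $\pi$ of $\Gamma_0$ without invariant vectors.

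Starting from $G_0=\Gamma_0\times Z$, we apply Proposition 2.2 repeatedly to obtain $G_0\to G_1\to\cdots$. Write $\Gamma_j=G_j/Z$, and keep the names $S,\mu$ for their images. At stage $j$ we use $S$, $\eta=2^{-j}$, and finite sets $\mathcal X_j,E_j$ chosen as follows.

(a) Enumerate the elements of coefficient sum zero in each $\mathbb Q(i)G_l$. For every $l\le j$, put the images of the first $j$ of them in $\mathcal X_j$.

(b) Choose $h_1,\dots,h_n\in G_j$ such that $\Psi_j(g)=\frac1n\sum_ih_igh_i^{-1}$ has reduced norm at most $2^{-j}$ for every $g\in S^j\setminus Z$. Put the elements $\Psi_j(g)(1-\mu)$ in $\mathcal X_j$.

(c) For each $x\in\mathcal X_j$ choose a finitely supported unit vector $\xi\in\ell^2(G_j)$ with $\|x\xi\|\ge\|x\|_r-2^{-j}$. Let $E_j$ contain all the sets $\operatorname{supp}\xi$ and $(\operatorname{supp}x)(\operatorname{supp}\xi)$, the set $SZ$, and the image of $E_{j-1}$.

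Condition (c) at earlier stages makes the image of $\Gamma_0$ in $\Gamma_j$ nontrivial. This image is torsion-free and Kazhdan, hence non-amenable. So $\Gamma_j$ is a non-elementary torsion-free hyperbolic group. Such groups have Powers' averaging property [dlH], which is statement (b) in $\Gamma_j$. It lifts to $G_j$, because passing to a quotient cannot decrease the reduced norm of an element with nonnegative coefficients.

Let $G=\varinjlim G_j$ and $\Gamma=G/Z$. Each $E_j$ injects into $G$. The group $\Gamma$ is torsion-free, and the image of $\Gamma_0$ in it is again non-amenable.

**The full algebra.** If $x\in\mathcal X_j$ has image $x'\in\mathbb CG$, then
$$\|x'\|_{\max}\le\|x\|_r+2^{-j}\le\|x'\|_r+2^{1-j}.\tag{2.1}$$
By (a), the regular representation $\lambda$ is isometric on the kernel of the trivial representation of $C^*(G)$. That kernel has codimension one, and $\ker\lambda\ne0$ because $G$ is non-amenable. So $\ker\lambda$ is spanned by a central projection $p$ with $gp=p$ for all $g$. This proves (2).

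Let $H<G$ be a proper subgroup. The orthogonal complement of the $G$-invariant vectors in $\ell^2(G/H)$ contains a nonzero $H$-invariant vector. By (2) it is weakly contained in $\lambda$, so $H$ is amenable. In particular $\Gamma_0\to G$ is onto. Thus $G$ is Kazhdan and is generated by $S$.

**Simplicity.** Let $g\in G\setminus Z$. For large $j$, (b) and (2.1) give
$$\|\Psi_j(g)\|_{C^*_r(G)}\le3\cdot2^{-j}/\zeta.$$
Hence the averaging maps $\Psi_j$ converge pointwise on $C^*_r(G)$ to the canonical expectation onto $\mathbb CZ$. On $eC^*_r(G)$ this expectation is $a\mapsto\tau(a)e$, where $\tau$ is a faithful tracial state. Since $\Psi_j$ preserves ideals and traces, (3) follows.

In particular $C^*_r(\Gamma)$ is simple, so $\Gamma$ has no nontrivial amenable normal subgroup. Therefore $\Gamma$ is simple and the centre of $G$ is $Z$. This completes (1).

**Exactness.** Fix $j$. Every finite $Y\subset\Gamma$ lifts isomorphically, as an $S$-labelled graph, to some $\Gamma_l$ with $l>j$. Apply liftability successively at stages $l-1,\dots,j$. After deleting at most $2^{1-j}|Y|$ points in total, all components have size at most $|U_j|$, where $U_j$ is the set given by liftability at stage $j$.

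A bounded-degree graph is *locally hyperfinite* if, for every $\eta>0$, its finite subgraphs can be cut into pieces of uniformly bounded size by deleting an $\eta$-fraction of their vertices. We have shown this for the Cayley graph of $\Gamma$. Elek [El, §§3–4] proves that it implies property A. Hence $G$ has property A, and $C^*_r(G)$ is exact [BO, Chapter 5]. Now (4) follows from (2). ∎

### Proof of Corollary B

Take $Z=\{1,z\}$. Let $\omega$ be the $\{\pm1\}$-valued cocycle of the extension $G\to\Gamma$, and let $\mathcal B$ be the associated Fell line bundle. With $e=(1-z)/2$, Theorem A gives
$$C^*(\mathcal B)=eC^*(G)=eC^*_r(G)=C^*_r(\mathcal B),$$
and this algebra is simple and exact. It is not nuclear, since a hypertrace would restrict to an invariant mean on $\ell^\infty(\Gamma)$.

For a line bundle, the approximation property says that some bounded net $\xi_i\in\ell^2(\Gamma)$ satisfies $\langle\lambda_g\xi_i,\xi_i\rangle\to1$ for all $g$. This too would make $\Gamma$ amenable.

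Let $A$ be $\mathcal K(\ell^2\Gamma)$ or $\mathcal O_2$. There is an $\omega$-representation $v:\Gamma\to U(M(A))$. In the first case take the twisted regular representation. In the second, use the fact that separable unital exact algebras embed unitally in $\mathcal O_2$ [KP].

For $\alpha=\operatorname{Ad}v$, the usual untwisting of an inner action gives
$$A\rtimes_{\alpha,\max}\Gamma=A\otimes_{\max}C^*(\mathcal B)=A\otimes_{\min}C^*_r(\mathcal B)=A\rtimes_{\alpha,r}\Gamma.$$
This algebra is not nuclear, although $A$ is. Hence $\alpha$ is not amenable [AD]. ∎

## 3. The relations

We now prove Proposition 2.1. Fix a finite aspherical presentation of $\Gamma$. By adding generators and enlarging $S$, we may assume that $S$ is the unit ball. Let $L\ge1$ bound the lengths $|\bar g_\sigma|$ in all the signed sums.

For $g\in\Gamma$, let $\gamma(g)$ be the lexicographically first geodesic word representing $g$. Subwords of these words are again of this form, so they are determined by their values in $\Gamma$.

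We call $G$, the presentation, $m$ and the signed sums the *data*. The parameter $R$ will be a large multiple of $m+1$.

### The group $G'$

For each $\nu$, let $Q_\nu$ be the coordinate vector space over $\mathbb F_2$ with $q_\nu=s_\nu^{R/(m+1)}$ elements. Put
$$T_\nu=Q_\nu^{m+1},\qquad N_\nu=|T_\nu|=s_\nu^R,\qquad T=\bigsqcup_\nu T_\nu.$$
For each $\nu$, each $i,j\in Q_\nu$ and each $1\le k\le m$, introduce $R$ new letters. Let the *block* $a(\nu,i,k,j)$ be their product in a fixed order. Different blocks use disjoint sets of letters. Let $F$ be the free group on all these letters.

The *colour* of $t=(t^0,\dots,t^m)\in T_\nu$ is $(\nu,t^0)$. Writing $t^0_1$ for the first coordinate of $t^0$, put
$$a_t=\prod_{k=1}^ma(\nu,t^0,k,t^k),\qquad \epsilon_t=(-1)^{t^0_1+t^1\cdot t^2+\cdots+t^{m-1}\cdot t^m}.$$

For $w=(\sigma_1,\dots,\sigma_R)\in\Sigma_\nu^R$, put $g_w=g_{\sigma_1}\cdots g_{\sigma_R}$ and $\epsilon_w=\prod_i\epsilon_{\sigma_i}$. Exactly half the signs are positive, both on $T_\nu$ and on $\Sigma_\nu^R$. A *matching* is a family of sign-preserving bijections $T_\nu\to\Sigma_\nu^R$, written $t\mapsto w(t)$.

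The group $\widetilde P=G*_Z(Z\times F)$ is a central extension of $P=\Gamma*F$ by $Z$. Given a matching, set
$$\gamma_t=\gamma(\bar g_{w(t)}),\qquad r_t=a_t\gamma_t^{-1},$$
$$G'=\widetilde P/\langle\!\langle a_tg_{w(t)}^{-1}:t\in T\rangle\!\rangle,\qquad \Gamma'=P/\langle\!\langle r_t:t\in T\rangle\!\rangle.$$
Let $\varphi:G\to G'$ be the natural map. Each $r_t$ is a geodesic word in $P$ of length at most
$$\rho:=2(m+L)R.$$

**Lemma 3.1.** *For every matching, $\|\varphi(y_\nu)\|_{\max}\le s_\nu^{1/2+1/(m+1)}$.*

*Proof.* We suppress $\nu$. Let $\Omega=((-1)^{j\cdot j'})_{j,j'\in Q}$, and let $\mathbf 1$ be the column of $q$ ones. Both have norm $\sqrt q$. Let $V_{i,k}$ be the diagonal unitary matrix with entries $a(i,k,j)$, $j\in Q$. In $\mathbb CG'$,
$$\varphi(y)^R=\sum_t\epsilon_ta_t=\sum_{i\in Q}(-1)^{i_1}\,\mathbf 1^*V_{i,1}\Omega V_{i,2}\Omega\cdots\Omega V_{i,m}\mathbf 1.$$
This has norm at most $q\cdot q^{(m+1)/2}$. Since $y$ is self-adjoint, we may take $R$-th roots. ∎

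It remains to find a matching for which $G'$ is admissible and $\varphi$ is liftable and injective on $E$.

### Hyperbolic geometry

Let $X$ be the Cayley graph of $P$. It consists of isometrically embedded copies of the Cayley graph of $\Gamma$, called *sheets*, joined by $F$-edges. Each $F$-edge separates $X$. Hence $X$ is $\delta$-hyperbolic with $\delta\ge1$ independent of $R$. We use the following facts; for the first three see [BH, III.H.1 and III.Γ.3].

**(H1)** Outside finitely many points, the comparison tripod of a geodesic triangle pairs each point with a point of another side, at distance at most $\delta$. The pairing consists of three isometries between intervals and preserves vertices. Also,
$$d(y,z)+d(x,o)\le\max\{d(x,y)+d(z,o),\ d(x,z)+d(y,o)\}+2\delta.$$

**(H2)** A geodesic lies within $O(\log\ell)$ of any path of length at most $\ell$ with the same endpoints, for $\ell\ge2$.

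**(H3)** For $h\in\Gamma\setminus\{1\}$, the centralizer of $h$ has $O(r+1)$ elements of length at most $r$, uniformly in $h$. Indeed, it is cyclic, and translation lengths of nontrivial elements are bounded below.

**(H4)** Suppose a geodesic $I$ of length greater than $2d$ lies in a sheet, and the endpoints of a path $I'$ are within $d$ of those of $I$. Then $I'$ contains an edge of that sheet. To see this, apply the retraction of $X$ onto the sheet, which collapses all other edges.

### Diagrams

Let $B$ be the aspherical presentation complex of $P$. Let $B'$ be obtained by attaching a cell along each $r_t$. Put $\mathcal C=\pi_2(B',B)$, with boundary map $\partial:\mathcal C\to P$. Then
$$\ker\partial=\pi_2(B'),\qquad \operatorname{im}\partial=\ker(P\to\Gamma').$$
By Whitehead's theorem [Wh], $\mathcal C$ is the free crossed $P$-module on the new cells $e_t$, with $\partial e_t=r_t$.

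Let $n(c)$ be the word length of $c\in\mathcal C$ in the generators $u\cdot e_t$, where $u\in P$ and $t\in T$. It is invariant under $P$, so changing base points does not affect it.

A *diagram* is a finite connected graph in a disc, containing the boundary circle. Its edges are labelled by possibly empty words in the generators of $P$. Each face is either a *relator face*, labelled $r_t^{\pm1}$, or a *trivial face*, whose label is trivial in $P$.

Since $\pi_2(B)=0$, a diagram $\Delta$ determines a class $[\Delta]\in\mathcal C$. This class is unchanged by subdividing edges, by splitting or merging trivial faces, and by replacing a subdisc with one having the same boundary and class.

The number of relator faces of $\Delta$ is at least $n([\Delta])$. Call $\Delta$ *minimal* if equality holds. Subdiscs of minimal diagrams are minimal.

A *cut diagram* has pairwise disjoint closed relator discs in its interior, exactly one trivial face, and no vertices of degree one. The edges not on the relator circles or the outer circle are the *cuts*. If there are $n$ relator faces, contracting the $n+1$ circles to points gives a tree. So the cuts form at most $2n$ arcs.

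We always replace the labels of these arcs by geodesic words. The sum of their lengths is the *cut length*. Every $c\in\mathcal C$ has a minimal cut diagram with any prescribed boundary word representing $\partial c$: join the relator discs to the base point by the conjugating words in a shortest expression for $c$.

The boundary of the trivial face of a cut diagram lifts to a closed path $\Pi$ in $X$. Minimality has the following consequence.

**(No dipoles.)** *In a minimal cut diagram, take two faces labelled $r_t$ and $r_t^{-1}$. Two points of $\Pi$ coming from the same position of $r_t$ on these two faces cannot coincide in $X$.*

Otherwise we could join the two points across the trivial face by an edge with empty label. The two faces would then contribute mutually inverse elements of $\mathcal C$, and so cancel.

Call a cut diagram *$K$-small* if it has at most $K$ relator faces and its boundary word is a concatenation of at most $K$ geodesic words. Break $\Pi$ at the ends of these words, of the cut arcs, and of the words $a_t$ and $\gamma_t$. It becomes a geodesic polygon with at most $11K$ sides.

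## 4. The entropy estimate

Write $\ell(v)$ for the length of a word $v$, and $H$ for Shannon entropy.

**Lemma 4.1.** *Fix one of the signed sums and an integer $p$. Let $w$ be a random element of $\Sigma^R$, with any distribution, and put $g=\bar g_w$. Cut $\gamma(g)$ into $p$ consecutive subwords with values $u_1,\dots,u_p$. Then*
$$H(w\mid g)+\tfrac12\sum_jH(u_j)\le R\log A+O_p(\log R).$$

*Proof.* Let $M_k(u)$ be the number of words in $\Sigma^k$ with value $u$ in $\Gamma$. Then $\|M_k\|_2\le A^k$.

A word with value $g$ traces a path of length at most $LR$. Apply (H2) successively to the remaining portions of this path. It follows that the path passes, in order, within distance $r=O_p(\log R)$ of the division points of $\gamma(g)$. Define
$$\psi(u)=\sum_{k=0}^R\ \sum_{h,h'\in\Gamma,\ |h|,|h'|\le r}A^{-k}M_k(huh').$$
Splitting the path at these passage times gives
$$M_R(g)\le A^R\prod_j\psi(u_j).$$
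Moreover $\|\psi\|_2\le R^{O_p(1)}$.

We have $H(w\mid g)\le\mathbb E\log M_R(g)$. By Jensen's inequality,
$$H(u_j)+2\,\mathbb E\log\psi(u_j)\le\log\|\psi\|_2^2.$$
Combining these inequalities proves the lemma. ∎

**Proposition 4.2.** *There is $\kappa\in(0,1]$, depending only on the data, with the following property. For all $K,D$ and all sufficiently large $R$, there is a matching such that every minimal $K$-small cut diagram of cut length at most $D$ satisfies*
$$\ell(v)\ge\kappa Rn,$$
*where $v$ is its boundary word and $n$ is its number of relator faces.*

*Proof.* In this proof, $C$ denotes constants depending only on the data. Constants in $O(\cdot)$ may also depend on $K$ and $D$. We choose $\kappa$ at the end.

Suppose that every matching has a diagram violating the inequality, and choose one for each matching. Thus $n\ge1$ and $\ell(v)<\kappa Rn$.

Let $t_1,\dots,t_p$ be the distinct indices on its relator faces, ordered so that their multiplicities satisfy $m_1\ge\dots\ge m_p$. Write $t_{i(f)}$ for the index on the face $f$. Put $w_i=w(t_i)$ and $g_i=\bar g_{w_i}$. Put $N_i=N_\nu$ when $t_i\in T_\nu$.

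**Step 1: pairing the blocks.** Choose a position in $\{1,\dots,R\}$ such that letters in that position of their block occur at most
$$b=(\ell(v)+2D)/R$$
times on the outer and cut sides of $\Pi$.

Each $F$-edge separates $X$, so $\Pi$ crosses it equally often in both directions. Pair the opposite crossings of edges in the chosen position. This pairs all but at most $b$ of the $mn$ block occurrences $(f,k)$.

Paired occurrences are copies of the same block. So they have the same colour, the same $k$, and the same coordinate $t^k$. Their faces have opposite orientations. Since there are no dipoles, these faces carry different indices $t$.

**Step 2: pairing the words $\gamma_t$.** Triangulate $\Pi$ by geodesic diagonals, and compose the pairings (H1) across the diagonals. Each point reaches another side of $\Pi$ after crossing each triangle at most once.

We obtain $O(1)$ pairs of equally long subsegments of sides, called *bands*, which partition $\Pi$ apart from $O(1)$ edges. The two segments of a band are traversed in opposite directions by $\Pi$, and corresponding vertices are at distance $O(1)$.

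Keep only those bands whose two segments both lie on words $\gamma_t$ and in a common sheet. By (H4), they cover the words $\gamma_t$ on all the faces, apart from total length $\ell(v)+O(1)$.

Each of these bands identifies an interval $I\subset[0,|g_i|]$ on one face with an interval $I'\subset[0,|g_{i'}|]$ on the same or another face. The identification is a translation or a reflection. If $i=i'$ and it is a reflection, split the band at the centre of the reflection, discarding at most one edge from each segment. In this case we may therefore assume that $I$ and $I'$ have disjoint interiors.

Let $u_i(J)$ be the value of the subword of $\gamma(g_i)$ on an interval $J$. For corresponding subintervals $J\subset I$ and $J'\subset I'$, we have
$$u_{i'}(J')=h\,u_i(J)^{\pm1}h'\qquad\text{with }h,h'\in\Gamma\text{ of length }O(1).\tag{4.1}$$
Thus each of these two elements determines the other up to $O(1)$ possibilities.

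**Step 3: a lower bound for the entropy.** The *type* of the chosen diagram records:

- $n$, $\ell(v)$ and the function $f\mapsto i(f)$;
- the set $T_\nu$ containing each $t_i$, and which $t_i$ have equal colours;
- the lengths $|g_i|$;
- the pairing of block occurrences;
- the faces, intervals and orientations of all the bands.

There are $R^{O(1)}$ types. Choose a matching uniformly at random and condition on a most likely type. All entropies below refer to this conditional distribution.

Before conditioning, the probability that the matching takes $j$ prescribed distinct indices to $j$ prescribed words is at most $\prod_{i\le j}(N_i/2-K)^{-1}$. Conditioning multiplies probabilities by at most $R^{O(1)}$. Hence
$$H(t_1,w_1,\dots,t_j,w_j)\ge\sum_{i\le j}\log N_i-O(\log R).$$

Put $\alpha_i=H(t_i\mid t_1,\dots,t_{i-1})$ and $\beta_i=H(w_i\mid w_1,\dots,w_{i-1})$. The left side above is at most $\sum_{i\le j}(\alpha_i+\beta_i)$. Multiply by $m_j-m_{j+1}\ge0$, with $m_{p+1}=0$, and sum over $j$. Writing $\Lambda=\sum_f\log N_{i(f)}$, we get
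$$\sum_f(\alpha_{i(f)}+\beta_{i(f)})\ge\Lambda-O(\log R).\tag{4.2}$$

**Step 4: the entropy of the indices.** Fix $\nu$. Suppose $n_\nu$ faces have indices in $T_\nu$, and $b_\nu$ of their block occurrences are unpaired. Call a face $f$ a *leader* if $t_{i(f)}$ is the first of $t_1,\dots,t_p$ with its colour. Let $l$ be the number of leaders among these $n_\nu$ faces.

In each pair of block occurrences, the face with the larger $i(f)$ has one coordinate determined by earlier indices. For each non-leader, the coordinate $t^0$ is also determined by earlier indices. So the sum of $\alpha_{i(f)}$ over these faces is at most
$$\Big(mn_\nu-\frac{mn_\nu-b_\nu}{2}+l\Big)\log q_\nu.$$

All leaders of one colour carry the same index. Thus two leaders are never paired. A non-leader is paired with leaders in at most $m-1$ of its blocks, since otherwise it would carry their index. Hence
$$ml\le(m-1)(n_\nu-l)+b_\nu,\qquad\text{and so}\qquad l\le\Big(\frac12-\frac1{4m}\Big)n_\nu+\frac{b_\nu}3.$$
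Now use $\log N_\nu=(m+1)\log q_\nu$ and sum over $\nu$:
$$\sum_f\alpha_{i(f)}\le(\tfrac12-2\theta)\Lambda+C\ell(v)+O(1).\tag{4.3}$$

**Step 5: the entropy of the words.** For integer intervals in $[0,|g_i|]$, define
$$\mu_i([a,a'])=H\big(u_i([a,a'])\mid g_1,\dots,g_{i-1},u_i([0,a])\big).$$
By the chain rule, $\mu_i$ is additive and has total mass $H(g_i\mid g_1,\dots,g_{i-1})$. Also $\mu_i(I)\le H(u_i(I))\le C|I|$.

We claim that every band satisfies
$$\min\{\mu_i(I),\mu_{i'}(I')\}=O(\sqrt R).\tag{4.4}$$
If $i\ne i'$, apply (4.1) to the interval with the larger index. If $i=i'$ and the identification is a reflection, apply (4.1) to the later interval. In both cases the minimum is $O(1)$.

Otherwise $i=i'$, and we may assume $I'=I+\sigma$ with $\sigma\ge0$.

If $\sigma\ge\sqrt R$, divide $I'$ into $O(\sqrt R)$ intervals of length at most $\sigma$. By (4.1), the prefix preceding each of them determines it up to $O(1)$ possibilities. So $\mu_i(I')=O(\sqrt R)$.

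Suppose $\sigma<\sqrt R$. We may assume that $J=I\cap I'=[a,a']$ is nonempty, as otherwise $|I|<\sqrt R$. The two points at position $a$ on the two segments differ by an element $h\in\Gamma$ of length $O(\sqrt R)$. Likewise, the two points at position $a'$ differ by such an element $h'$, and
$$u_i(J)^{-1}h\,u_i(J)=h'.$$
The two faces have opposite orientations, because the identification is a translation. So $h\ne1$, since there are no dipoles.

There are $e^{O(\sqrt R)}$ choices for $(h,h')$. By (H3), each leaves $O(R)$ choices for $u_i(J)$. Thus $H(u_i(J))=O(\sqrt R)$. Since $|I'\setminus J|<\sqrt R$, this proves (4.4).

By (4.1), the entropies of $u_i(I)$ and $u_{i'}(I')$ differ by $O(1)$. Therefore (4.4) gives
$$\mu_i(I)+\mu_{i'}(I')\le\tfrac12H(u_i(I))+\tfrac12H(u_{i'}(I'))+O(\sqrt R).$$

Let $\mathcal P_f$ be the partition of $[0,|g_{i(f)}|]$ into the band intervals on $f$ and the complementary intervals. Summing over all bands, we find
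$$\sum_fH(g_{i(f)}\mid g_1,\dots,g_{i(f)-1})\le\tfrac12\sum_f\sum_{I\in\mathcal P_f}H(u_{i(f)}(I))+C\ell(v)+O(\sqrt R).$$

Now $\beta_i\le H(w_i\mid g_i)+H(g_i\mid g_1,\dots,g_{i-1})$. Apply Lemma 4.1 to each face and use $A_\nu\le s_\nu^{1/2+\theta}$:
$$\sum_f\beta_{i(f)}\le(\tfrac12+\theta)\Lambda+C\ell(v)+O(\sqrt R).\tag{4.5}$$

**Conclusion.** Inequalities (4.2), (4.3) and (4.5) give
$$\theta nR\log2\le\theta\Lambda\le C\ell(v)+O(\sqrt R).$$
With $\kappa=\min\{1,\theta\log2/(2C)\}$, this contradicts $\ell(v)<\kappa Rn$ for large $R$. ∎

## 5. From small diagrams to all diagrams

We first remove the restriction on the cut length.

**Lemma 5.1.** *For every $K\ge2$ there is $D$ such that, for all large $R$, some matching has the following property. Every minimal $K$-small cut diagram can be replaced by one with the same boundary and class and with cut length at most $D$. Moreover, it satisfies $\ell(v)\ge\kappa Rn$.*

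*Proof.* Choose an integer $d$ such that, in geodesic polygons with at most $11K$ sides, each vertex on a side is within $d$ of a vertex on another side. Put $D=2K(2d+2)$. Take a matching from Proposition 4.2, with $\kappa R>2d$. The last assertion follows from the first, which we prove by induction on the cut length.

If the cut length exceeds $D$, some cut arc $\alpha$ has a middle vertex $x$ at distance greater than $d$ from both its ends. Consider $x$ on one of the two sides of $\Pi$ coming from $\alpha$. It is within $d$ of a vertex $y$ on another side. Draw a geodesically labelled chord from $x$ to $y$. This splits the trivial face in two.

If $y$ is not on the other side coming from $\alpha$, then one half of $\alpha$ separates the two trivial faces. Deleting that half gives a cut diagram of smaller cut length.

If $y$ is on the other side coming from $\alpha$, then the subarc between $x$ and $y$ separates the two trivial faces. If it is longer than $d$, deleting it again reduces the cut length.

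In the remaining case, the chord and the subarc form a simple cycle of length at most $2d$. This cycle encloses everything attached to one end of $\alpha$, and hence at least one relator face. Its interior is a minimal $K$-small cut diagram of smaller cut length. By induction and Proposition 4.2, $2d\ge\kappa R$, a contradiction. ∎

A *coarse diagram* is a diagram in which:

- each face is a triangle with three distinct vertices, multiple edges being allowed;
- each edge label is a geodesic word of length at most $\rho$;
- each relator face has one side labelled $r_t^{\pm1}$ and two sides with empty labels.

Its boundary is a *coarse word*, meaning a sequence of $p\ge2$ geodesic words of length at most $\rho$. We call $p$ its *size*.

**Lemma 5.2.** *There is an absolute constant $C_0$ with the following property, provided $\rho\ge32\delta$. Suppose a cut diagram has $n$ relator faces, cut length $l$, and a coarse boundary word of size $p$. Then there is a coarse diagram with the same boundary and class and at most $C_0(p+n+l/\rho)$ triangles.*

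*Proof.* Slide the ends of the cut arcs to the initial points of the relators or of the boundary words. This lengthens each arc by at most $2\rho$. Make each relator circle a triangle, and divide the arcs into geodesic edges of length at most $\rho$.

The trivial face now has $j=O(p+n+l/\rho)$ sides. Insert a triangulated collar along its boundary, with empty labels on the rungs. It remains to fill a simple $j$-gon whose vertices are mapped to $X$ with consecutive distances at most $\rho$. A bigon needs two triangles, so assume $j\ge3$.

Give a side of length $d$ the weight $\max(d,\rho/8)$. The total weight is at most $j\rho$. Whenever a side is longer than $\rho/2$, cut off a triangle so as to replace that side by its two halves, rounded to integers. This preserves the total weight.

When all sides have length at most $\rho/2$ and at least four sides remain, choose a vertex $x$ farthest from a fixed point $o$. Let $y,z$ be its neighbours. By (H1),
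$$d(y,z)\le\max\{d(x,y),d(x,z)\}+2\delta\le\rho.$$
Cutting off the triangle $xyz$ lowers the weight by at least $\rho/8-2\delta\ge\rho/16$. There are at most $16j$ such steps, and each is followed by at most one halving. So $O(j)$ triangles suffice. ∎

The next lemma is a form of Gromov's local-to-global principle. We deduce it from Miller's separator theorem [Mi], in the following form. A triangulated sphere with $v$ vertices and nonnegative face weights, none exceeding a quarter of the total, has a simple cycle of length $O(\sqrt v)$ with at most three quarters of the weight on each side. Miller's theorem allows faces of bounded size, so multiple edges can be handled by subdividing every edge once.

**Lemma 5.3.** *For every $C_1$ there is $K_0$ with the following property. Suppose that, in a triangulated disc, every simple cycle of length $p$ enclosing at most $K_0$ triangles encloses at most $C_1p$. Then every simple cycle of length $p$ encloses at most $2C_1p$ triangles.*

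*Proof.* Let $h(a)$ be the least ratio of perimeter to area among subdiscs of area at most $a$. Take a subdisc of area $a\ge4$ and perimeter $p$. Cone off its boundary, and give the original triangles weight one and the new ones weight zero. Take a separating cycle of length at most $c\sqrt a$, where $c$ is absolute.

If this cycle meets the boundary in at least two vertices, it divides the subdisc into discs of area at most $3a/4$. Their total perimeter is at most $p+2c\sqrt a$. Otherwise it encloses a subdisc of area between $a/4$ and $3a/4$, so $h(3a/4)\le4c/\sqrt a$. In both cases
$$p/a\ge h(3a/4)-4c/\sqrt a.$$
Iterating, every subdisc has ratio at least
$$\frac1{C_1}-4c\sum_{j\ge0}\big(K_0(4/3)^j\big)^{-1/2}.$$
This is at least $1/(2C_1)$ when $K_0$ is large. ∎

**Proposition 5.4.** *There is $C\ge1$, depending only on the data, such that for all large $R$ some matching has the following properties.*

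1. *For every $c\in\mathcal C$, every coarse word of size $p$ representing $\partial c$ bounds a coarse diagram of class $c$ with at most $Cp$ triangles.*
2. *$n(c)\le C|\partial c|/R$ for every $c\in\mathcal C$.*

*Proof.* Put $C_1=C_0(2+2(m+L)/\kappa)$. Take $K_0$ from Lemma 5.3 and an integer $K\ge\max(3K_0,4C_1)$. Apply Lemma 5.1 with this $K$, taking $R$ so large that $\rho\ge\max(D,32\delta)$.

Given $c$ and a coarse boundary word, choose a coarse diagram of that class and boundary with the fewest triangles. One exists by Lemma 5.2.

Consider a subdisc with at most $K_0$ triangles and perimeter $p'$. Its class has a minimal $K$-small cut diagram with the same boundary. By Lemma 5.1, we may take this to have cut length at most $\rho$ and at most $p'\rho/(\kappa R)$ relator faces. By Lemma 5.2, the subdisc can be replaced by one with at most $C_1p'$ triangles. By the choice of the diagram, it already has at most that many. Lemma 5.3 now gives (1) with constant $2C_1$.

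If $|\partial c|<\kappa R$, represent $\partial c$ by a coarse word of size two. Then $n(c)\le4C_1\le K$, and Lemma 5.1 forces $n(c)=0$. Otherwise, represent $\partial c$ by a coarse word of size at most
$$|\partial c|/\rho+2\le3|\partial c|/(\kappa R).$$
Thus both statements hold with $C=6C_1/\kappa$. ∎

Fix such a matching from now on.

**Corollary 5.5.** *The group $G'$ is admissible and $\varphi$ is a morphism. The kernel of $\bar\varphi$ contains no nontrivial element of length less than $R/C$. In particular, $\varphi$ is injective on $E$ for large $R$.*

*Proof.* Proposition 5.4(1) is a linear isoperimetric inequality for a finite presentation of $\Gamma'$, whose generating set is the ball of radius $\rho$ in $P$. So $\Gamma'$ is hyperbolic.

Proposition 5.4(2) gives the assertion about short elements and shows that $\partial$ is injective. Thus $\pi_2(B')=0$, and the finite 2-complex $B'$ is aspherical.

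The central extension $\widetilde P\to P$ is a crossed $P$-module. By freeness, $\partial$ lifts to an equivariant homomorphism $\widetilde\partial:\mathcal C\to\widetilde P$ with $\widetilde\partial e_t=a_tg_{w(t)}^{-1}$. Its image is $\ker(\widetilde P\to G')$. If $\widetilde\partial c\in Z$, then $\partial c=1$, and so $c=1$. Hence $Z$ embeds centrally in $G'$, with quotient $\Gamma'$. ∎

## 6. Liftability

The following lemma completes the proof of Proposition 2.1.

**Lemma 6.1.** *For every $\eta>0$, the morphism $\varphi$ is $(S,\eta)$-liftable when $R$ is large.*

*Proof.* Put $k=\lfloor R/(10C)\rfloor$, and let $U$ be the ball of radius $k$ in $\Gamma$. By Corollary 5.5, $\bar\varphi$ is injective on the ball of radius $4k$. Let $\Gamma$ act on $\Gamma'$ on the right through $\bar\varphi$, and put
$$d_\Gamma(y,y')=\inf\{|g|:g\in\Gamma,\ yg=y'\}.$$

It suffices to show that every finite nonempty $Y\subset\Gamma'$ has a nonempty subset $W$, contained in some set $yU$, such that
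$$|(WS\cap Y)\setminus W|\le\eta|W|.$$
We then delete $(WS\cap Y)\setminus W$ and repeat with $Y\setminus WS$.

Suppose some $Y$ has no such subset. All constants below are independent of $R$ and $Y$.

**Step 1: many well-separated geodesics.** Consider the following symmetric random walk on $Y$. With probability $1/2$ it stays put. Otherwise it chooses $g\in S$ uniformly and moves from $y$ to $yg$, provided $yg\in Y$.

By Cheeger's inequality, the transition operator compressed to any set $Y\cap yU$ has norm at most a constant $\beta<1$. Thus all $j$-step transition probabilities are at most $\beta^j$ for $j\le k$.

Run $4|Y|$ independent walks of length $k$, with uniformly distributed starting points. For a walk $e$, let $g_e\in\Gamma$ be the product of the steps actually made. Let $\gamma_e$ be the path in $\Gamma'$ that starts where $e$ starts and is labelled $\gamma(g_e)$. It is a $d_\Gamma$-geodesic. For a small constant $\tau>0$,
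$$\Pr(|g_e|\le\tau k)\le|S|^{\tau k}\beta^k\longrightarrow0.$$

Fix an integer $M$ with $M\ge12C\rho/(\tau k)$ for all large $R$, and put $d=M\delta$. Say that a walk $e'\ne e$ *shadows* $e$ if $\gamma_e$ has two vertices, at distance at least $\sqrt R$ from each other, both within $d_\Gamma$-distance $d$ of $\gamma_{e'}$.

If this happens, (H2) shows that $e'$ visits two points within $O(\log R)$ of $\gamma_e$ and at distance at least $\sqrt R/2$ from each other. Given $e$, there are $R^{O(1)}$ choices for these points and the times of the visits. By stationarity, each choice has probability at most $|Y|^{-1}\beta^{\sqrt R/2}$. So the probability that some walk shadows $e$ is at most $R^{O(1)}\beta^{\sqrt R/2}$, which tends to zero.

For large $R$ we can therefore select a family $\mathcal E$ of $2|Y|$ walks, all with $|g_e|>\tau k$, none of which shadows another.

**Step 2: a cycle whose relator cells cancel.** Regard $\mathcal E$ as the edge set of a graph on $Y$. Its cycle space $V\subset\mathbb F_2^{\mathcal E}$ has dimension at least $|Y|$.

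The universal cover $\widetilde B'$ is a contractible 2-complex. For $z\in V$, the 1-cycle $\sum_{e\in z}\gamma_e$ therefore bounds a unique 2-chain modulo two. Let $\Phi(z)$ be the part of this chain on lifts of the new cells $e_t$. The map $\Phi$ is linear.

Decompose $z$ into closed trails and apply Proposition 5.4(2) to each. Writing $|\cdot|$ for the size of the support, we obtain
$$|\Phi(z)|\le Ck|z|/R\le|Y|/5.$$
The average weight of a vector in a binary linear code is half the number of coordinates on which the code is nonzero. Hence
$$\dim\Phi(V)\le2|Y|/5<\dim V.$$

Choose $z\ne0$ with $\Phi(z)=0$, and put $p=|z|$. By Proposition 5.4(1), its closed trails bound coarse diagrams with at most $Cp$ triangles in total. Each $\gamma_e$ with $e\in z$ occurs exactly once as a boundary edge.

Lift these diagrams to $\widetilde B'$. Since $\Phi(z)=0$, their relator faces can be paired so that partners map to the same cell.

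**Step 3: following the pairings.** Give each edge of these diagrams the length of its label. In a trivial triangle, link the points paired by (H1). Also link corresponding points on the $r_t$-sides of partner faces.

Apart from finitely many points, each point of an interior edge has two links, and each boundary point has one. Links preserve the distance to the nearest integer position, so every chain of links is finite. The chain starting at a boundary point therefore ends at a different boundary point. This defines a fixed-point-free involution of the boundary, outside a finite set.

The total edge length is at most $3Cp\rho$, and the boundary length is at least $p\tau k$. Links preserve length measure. So the average number of points in a chain starting on the boundary is at most
$$6C\rho/(\tau k)\le M/2.$$
Hence, for some $e\in z$, at least half of $\gamma_e$ starts chains with at most $M$ points.

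These chains follow at most $2^M$ different sequences of sides. The starting points of the chains following one given sequence form an interval. We obtain a segment $I\subset\gamma_e$, with vertex endpoints and of length at least $\tau k/2^{M+1}-2$, which the involution maps isometrically onto a segment $I'$ of some $\gamma_{e'}$.

Develop the corresponding sequence of triangles in $X$. This is compatible with the map to $\widetilde B'$, because partner faces map to the same cell. The resulting lifts of $I$ and $I'$ have corresponding vertices within distance $d$. For large $R$, (H4) puts them in the same sheet. So corresponding vertices of $I$ and $I'$ are within $d_\Gamma$-distance $d$.

If $e'\ne e$, then $e'$ shadows $e$, contrary to the choice of $\mathcal E$.

If $e'=e$, the isometry $I\to I'$ moves vertices by at most $d$ along the geodesic $\gamma_e$. Since $|I|>2d$, it is not a reflection, so it is a translation by at most $d$. A nonzero translation of that size on $I$ is not the restriction of an involution, and the zero translation has fixed points. This is again a contradiction. ∎

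Lemma 3.1, Corollary 5.5 and Lemma 6.1 prove Proposition 2.1, and hence Theorem A and its corollaries.

## References

- [AD] C. Anantharaman-Delaroche, *Systèmes dynamiques non commutatifs et moyennabilité*, Math. Ann. 279 (1987).
- [BE] A. Buss, S. Echterhoff, *Weakly proper group actions, Mansfield's imprimitivity and twisted Landstad duality*, arXiv:1310.3934.
- [BEW] A. Buss, S. Echterhoff, R. Willett, *Amenability and weak containment for actions of locally compact groups on C\*-algebras*, arXiv:2003.03469.
- [BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.
- [BO] N. Brown, N. Ozawa, *C\*-Algebras and Finite-Dimensional Approximations*, AMS, 2008.
- [dlH] P. de la Harpe, *Groupes hyperboliques, algèbres d'opérateurs et un théorème de Jolissaint*, C. R. Acad. Sci. Paris 307 (1988).
- [dLS] T. de Laat, T. Siebenand, *Exotic group C\*-algebras of simple Lie groups with real rank one*, arXiv:1912.02128.
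- [El] G. Elek, *Uniform local amenability implies Property A*, Proc. Amer. Math. Soc. 149 (2021); arXiv:1912.00806.
- [Ex] R. Exel, *Amenability for Fell bundles*, J. reine angew. Math. 492 (1997).
- [FLZ] B. Fu, K. Li, J. Zhang, *Quasi-locality and weak containment for Roe algebras*, arXiv:2611.21255.
- [GM] M. Gerasimova, N. Monod, *A family of exotic group C\*-algebras*, arXiv:2305.01990.
- [Gr] M. Gromov, *Hyperbolic groups*, in Essays in Group Theory, Springer, 1987.
- [Ki] E. Kirchberg, *On non-semisplit extensions, tensor products and exactness of group C\*-algebras*, Invent. Math. 112 (1993).
- [KK] M. Kotowski, M. Kotowski, *Random groups and property (T): Żuk's theorem revisited*, J. London Math. Soc. 88 (2013).
- [KMQW] S. Kaliszewski, P. Muhly, J. Quigg, D. Williams, *Fell bundles and imprimitivity theorems: Mansfield's and Fell's theorems*, J. Aust. Math. Soc. 95 (2013).
- [KP] E. Kirchberg, N. C. Phillips, *Embedding of exact C\*-algebras in the Cuntz algebra $\mathcal O_2$*, J. reine angew. Math. 525 (2000).
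- [Ma] M. Matsumura, *A characterization of amenability of group actions on C\*-algebras*, J. Operator Theory 72 (2014).
- [Mi] G. Miller, *Finding small simple cycle separators for 2-connected planar graphs*, J. Comput. System Sci. 32 (1986).
- [Ok] R. Okayasu, *Free group C\*-algebras associated with $\ell_p$*, Internat. J. Math. 25 (2014).
- [Ol1] Y. Ollivier, *Sharp phase transition theorems for hyperbolicity of random groups*, Geom. Funct. Anal. 14 (2004).
- [Ol2] Y. Ollivier, *A January 2005 Invitation to Random Groups*, Ensaios Matemáticos 10, 2005.
- [Ols] A. Yu. Olshanskii, *On residualing homomorphisms and G-subgroups of hyperbolic groups*, Internat. J. Algebra Comput. 3 (1993).
- [Wa] S. Wassermann, *On tensor products of certain group C\*-algebras*, J. Funct. Anal. 23 (1976).
- [Wh] J. H. C. Whitehead, *Combinatorial homotopy II*, Bull. Amer. Math. Soc. 55 (1949).
- [Wie] M. Wiersma, *Constructions of exotic group C\*-algebras*, arXiv:1403.5223.
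- [Wil] R. Willett, *A non-amenable groupoid whose maximal and reduced C\*-algebras are the same*, Münster J. Math. 8 (2015).
- [Żu] A. Żuk, *Property (T) and Kazhdan constants for discrete groups*, Geom. Funct. Anal. 13 (2003).
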